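\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{bbm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbbm{1}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\LL}{\textup{L}}

\begin{document}

\title[Pointwise variation of multiple ergodic averages]{A pointwise variational estimate for multiple ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37A30; Secondary 42B25, 05D10}
\keywords{Multiple ergodic average, pointwise convergence, variation norm, nilpotent group, arithmetic progression}

\begin{abstract}
We study the averages $N^{-1}\sum_{n<N}f_1(T_1^nx)\cdots f_k(T_k^nx)$ for any number of measure-preserving transformations that commute or, more generally, generate a nilpotent group. Their almost everywhere convergence is a long-standing open problem. We prove the corresponding pointwise variational inequality up to a doubly logarithmic loss: for bounded functions and large enough $r$, the $r$-variation of the first $N$ averages has size $O(\sqrt{\log\log N})$ in every $\LL^p$, $p<\infty$. Consequently, at almost every point the number of fluctuations of a given size is at most a power of $\log\log N$, whereas estimates in norm lead to powers of $\log N$. The proof is an induction on exponential tail bounds. As byproducts we obtain a norm-variation estimate without any loss for nilpotent groups, and a pinned Szemer\'{e}di-type theorem for subsets of the unit cube that holds over very long ranges of scales.
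\end{abstract}

\maketitle

\section{Introduction}
Let $T_1,\ldots,T_k$ be invertible measure-preserving transformations of a probability space $(X,\mu)$. The \emph{multiple ergodic averages}
\begin{equation}\label{eq:averages}
A_N(x):=\frac1N\sum_{n=0}^{N-1}f_1(T_1^nx)\cdots f_k(T_k^nx)
\end{equation}
originate in Furstenberg's proof of Szemer\'{e}di's theorem \cite{Fur77}, where $T_i=T^i$. For bounded functions they converge in $\LL^2$. This was shown by Host and Kra \cite{HK05} and Ziegler \cite{Zie07} for powers of one transformation, by Tao \cite{Tao08} for commuting transformations, and by Walsh \cite{Wal12} for transformations generating a nilpotent group.

Almost everywhere convergence of \eqref{eq:averages} is the linear case of the Furstenberg--Bergelson--Leibman conjecture \cite{BL02}. Bourgain \cite{Bou90} proved it for two powers of one transformation. It is also known for commuting transformations of distal systems \cite{HSY19,DS18}, and there are analogous results for polynomial iterates of distinct degrees \cite{KMT22,KMPWW}. To the best of our knowledge, it is open for every $k\geq3$, even when $T_i=T^i$.

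One can measure how far a sequence is from being convergent by counting its fluctuations. For $\varepsilon>0$ let $\mathcal{F}_\varepsilon(N,x)$ be the largest $K$ for which there are integers
\[ 1\leq m_1<n_1\leq m_2<n_2\leq\cdots\leq m_K<n_K\leq N \]
with $|A_{n_a}(x)-A_{m_a}(x)|\geq\varepsilon$ for each $a$. Convergence at $x$ means that this number stays bounded as $N\to\infty$, for every $\varepsilon$. For bounded functions the trivial estimate is $O(\varepsilon^{-1}\log N)$, that is, boundedly many fluctuations per dyadic scale.

The same question about scales lies behind density theorems in the Euclidean space. Durcik and Kova\v{c} \cite{DK22} showed that, for suitable $p$ and $d$, a positive measure subset of $[0,1]^d$ contains arithmetic progressions with all $\ell^p$-lengths of gaps from an interval whose size is controlled by the measure of the set. Their main analytic step \cite[Proposition~6]{DK22} says that a smoothed count of progressions changes appreciably at only a few of $J$ dyadic scales. It descends from cancellation estimates for multilinear Hilbert transforms due to Tao \cite{Tao16}, Zorin-Kranich \cite{ZK17}, and Durcik, Kova\v{c}, and Thiele \cite{DKT19}. The ergodic counterparts are the norm-variation estimates
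\begin{equation}\label{eq:normvar}
\sum_j\|A_{N_j}-A_{N_{j-1}}\|_{\LL^2}^r\leq C,
\end{equation}
asked for by Avigad and Rute \cite{AR15}. These were proved with $r=2$ for two commuting transformations \cite{DKST19} and with $r>4$ for three \cite{DST23}.

All these estimates are integrated in $x$. They pay little attention to a scale at which the averages jump on a set of small measure, although different points may well jump at different scales. For this reason \eqref{eq:normvar} with an exponent $r>2$ only bounds $\mathcal{F}_\varepsilon(N,x)$ by roughly $(\log N)^{1-2/r}$. We are not aware of any bound below a power of $\log N$ for general systems with $k\geq3$. Our first result gains a further logarithm.

\begin{theorem}\label{thm:fluctuations}
For all positive integers $k$ and $s$ there exists a constant $C(k,s)$ with the following property. Suppose that $T_1,\ldots,T_k$ generate a nilpotent group of step at most $s$, and that $f_i\in\LL^{p_i}(X)$, where $1\leq p_i\leq\infty$ and $\sum_i1/p_i\leq1$. Then for almost every $x\in X$ and every $\varepsilon>0$ we have
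\[ \mathcal{F}_\varepsilon(N,x)=O_{x,\varepsilon}\big((\log\log N)^{C(k,s)}\big)\quad\text{as }N\to\infty. \]
For commuting transformations one can take any number greater than $2^{k-1}$ as the exponent.
\end{theorem}

Theorem~\ref{thm:fluctuations} is a consequence of a variational inequality, which we formulate in a generality that also covers the Euclidean setting. Let $\Gamma$ be either $\mathbb{Z}^d$ or $\mathbb{R}^d$. A \emph{scale} is a positive integer in the former case and a positive real number in the latter. Let $\nu_\lambda$ be the uniform probability measure on $[0,\lambda)^d\cap\Gamma$. Given measure-preserving actions $T_i=(T_i^n)_{n\in\Gamma}$, we put
\[ A_\lambda(x):=\int_\Gamma f_1(T_1^nx)\cdots f_k(T_k^nx)\dd\nu_\lambda(n). \]
The \emph{pointwise $r$-variation} over a set of scales $\Lambda$ is
\[ V^r_\Lambda(x):=\sup\Big(\sum_{a=1}^{M}|A_{\lambda_a}(x)-A_{\lambda_{a-1}}(x)|^r\Big)^{1/r}, \]
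the supremum being taken over all $M$ and all $\lambda_0<\cdots<\lambda_M$ from $\Lambda$.

\begin{theorem}\label{thm:main}
For all positive integers $k$ and $s$ there exists a positive integer $h=h(k,s)$, equal to $k$ when $s=1$, with the following property. Suppose that the transformations $T_i^n$, $1\leq i\leq k$, $n\in\Gamma$, generate a nilpotent group of step at most $s$, and that $|f_i|\leq1$. Let $J\geq2$ and let $\Lambda$ be a set of scales that either has at most $J$ elements or lies in an interval of the form $[\alpha,e^J\alpha]$. Then for $r>2^h$ and $1\leq p<\infty$ we have
\[ \|V^r_\Lambda\|_{\LL^p(X)}\lesssim_{d,h,r}\sqrt{p(p+\log J)}. \]
\end{theorem}

In words, the pointwise variation of $A_1,\ldots,A_N$ has size $O(\sqrt{\log\log N})$, and the form of this loss depends neither on the number of transformations nor on the step of the group. The same inequality without the term $\log J$ would prove almost everywhere convergence. Loss-free variational inequalities are known for one transformation \cite{Bou89,JKRW98} and for bilinear averages along powers of one transformation \cite{DOP17}. We do not remove the loss, so the conjecture itself remains open.

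Since $J$ can be the mere number of scales, the loss does disappear if the norm is taken before the variation.

\begin{corollary}\label{cor:norm}
Under the assumptions of Theorem~\ref{thm:main} on the actions and the functions, for $1\leq p<\infty$, $r>\max\{p,2^h\}$, and arbitrary scales $\lambda_0<\cdots<\lambda_M$ we have
\[ \sum_{a=1}^{M}\|A_{\lambda_a}-A_{\lambda_{a-1}}\|_{\LL^p(X)}^r\lesssim_{d,h,p,r}1. \]
\end{corollary}

This is a quantitative form of Walsh's theorem for linear iterates. For commuting transformations and $p=2$ we make no claim of novelty. Besides \cite{DKST19,DST23}, we recall a 2026 announcement of \eqref{eq:normvar} for any number of commuting transformations by van Doorn, Durcik, Roos, Slav\'{\i}kov\'{a}, and Thiele. We also recall announcements by OpenAI of loss-free pointwise results for the triangular Hilbert transform and for mixing transformations. We have not consulted these works and nothing below depends on them. An $\LL^3$ bound for the trilinear Hilbert transform was announced in \cite{OAI26}; its statement involves no supremum over scales.

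Finally, we return to the unit cube. For $A\subseteq[0,1]^d$ and $n\geq3$ the quantity
\[ \mathcal{P}_\lambda(A;x):=\frac1{\lambda^d}\int_{[0,\lambda]^d}\prod_{i=1}^{n-1}\one_A(x+iy)\dd y \]
counts $n$-term progressions in $A$ that start at a given point $x\in A$. In the spirit of Bourgain's pinned distance theorem \cite{Bou86}, one wants the same point $x$ to work at many scales simultaneously.

\begin{theorem}\label{thm:pinned}
For all integers $n\geq3$, $d\geq1$ and every $0<\gamma\leq1$ there exists a constant $c=c(n,d,\gamma)>0$ with the following property. For every $J\geq2$ and every measurable set $A\subseteq[0,1]^d$ there is an interval $[\alpha,\beta]\subseteq[2^{-J},1]$ with
\[ \log_2\frac\beta\alpha\geq\frac{cJ}{(\log J)^{2^{n-2}}} \]
such that all $x\in A$ outside a set of measure at most $\gamma$ satisfy $\mathcal{P}_\lambda(A;x)\geq c$ for every $\lambda\in[\alpha,\beta]$.
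\end{theorem}

Thus the range comprises $J^{1-o(1)}$ of the $J$ available dyadic scales. Combining \eqref{eq:normvar} for some $r>2$ with a union bound would give only a fixed power of $J$ smaller than $1$.

Let us comment on the method. We pass to dual functions and use the fact that a dual function built at a coarse scale looks, at much finer scales, like an average associated with a simpler system. This is the reduction introduced by Walsh \cite{Wal12}. Orthogonality of such layers was also used by Bourgain, Furstenberg, Katznelson, and Ornstein in the appendix to \cite{Bou89}, and the exponents $2^{-h}$ arise from repeated squaring, as in \cite{DKT19}.

The difficulty in the pointwise problem is that the scales are chosen separately for each $x$. The points that choose a given scale may form a set of measure $1/J$, and this set can hide inside the exceptional set of the simpler system. The new step is to run the induction on \emph{exponential tail bounds}, which make exceptional sets of measure $J^{-O(1)}$ available at a logarithmic price. In return, we have to work relative to a very sparse set. We do so by sorting the scales according to the local density of that set, in the manner of Calder\'{o}n and Zygmund. Linearity of the iterates is essential here, which leaves the following question.

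\begin{problem}
Prove or disprove that Theorem~\ref{thm:fluctuations} remains valid for polynomial iterates.
\end{problem}

The paper is organized as follows. Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:quantities} reduces Theorems~\ref{thm:fluctuations} and \ref{thm:main} and Corollary~\ref{cor:norm} to two propositions, which are proved in Sections~\ref{sec:algebraic} and \ref{sec:analytic}. Section~\ref{sec:pinned} proves Theorem~\ref{thm:pinned}. The only outside results we use are the maximal ergodic theorem and, in Section~\ref{sec:pinned}, a continuous form of Szemer\'{e}di's theorem.

\section{Notation}\label{sec:notation}
For nonnegative quantities we write $Y\lesssim_PZ$ or $Y=O_P(Z)$ if $Y\leq CZ$ with a finite constant $C$ depending only on the parameters $P$. Logarithms are natural unless a base is indicated. The total variation norm of a measure is written $\|\cdot\|$, and $\langle u,v\rangle:=\int_Xu\overline v\dd\mu$.

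An \emph{action} is a family $T=(T^n)_{n\in\Gamma}$ of measure-preserving bijections of $X$ such that $T^{m+n}=T^mT^n$ and the map $(n,x)\mapsto T^nx$ is measurable. Group relations and bounds on functions are assumed to hold everywhere. For $\Gamma=\mathbb{Z}^d$ this can always be arranged by discarding a null set.

Write $Q_\lambda:=[0,\lambda)^d\cap\Gamma$ and $B_\lambda:=[-\lambda,\lambda)^d\cap\Gamma$. These sets have Haar measures $\lambda^d$ and $(2\lambda)^d$. For scales $\lambda\leq\lambda'$ we have
\begin{equation}\label{eq:lipschitz}
\|\nu_{\lambda'}-\nu_\lambda\|=2\big(1-(\lambda/\lambda')^d\big)\leq2d\log(\lambda'/\lambda)
\end{equation}
and
\begin{equation}\label{eq:folner}
\|\nu_{\lambda'}(\cdot+n)-\nu_{\lambda'}\|\leq2d\lambda/\lambda'\quad\text{for }n\in Q_\lambda.
\end{equation}
By \eqref{eq:lipschitz} the averages of bounded functions are continuous in $\lambda$, so all suprema over scales below are measurable.

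Let $M^T_\lambda f(x)$ denote the average of $f(T^nx)$ over $n\in B_\lambda$. The \emph{maximal ergodic theorem} \cite{Wie39} states that
\begin{equation}\label{eq:maximal}
\mu\Big(\sup_\lambda M_\lambda^T|f|>\theta\Big)\lesssim_d\frac{\|f\|_{\LL^1}}{\theta}
\end{equation}
for every action $T$ and every $\theta>0$.

\section{Quantities that detect fluctuations}\label{sec:quantities}
A \emph{system} is a finite set $\mathcal{T}$ of actions. Its averages are
\[ A_\lambda(x)=\int_\Gamma\prod_{S\in\mathcal{T}}f_S(S^nx)\dd\nu_\lambda(n),\qquad|f_S|\leq1. \]
Repeated actions are merged by multiplying the corresponding functions, and the averages of the empty system equal $1$.

For $T\in\mathcal{T}$ and $m\in\Gamma$ the \emph{reduction} of $\mathcal{T}$ at $T$ is the system
\[ \mathcal{T}(T,m):=\bigcup_{S\in\mathcal{T}\setminus\{T\}}\{S,\ T^mST^{-m}\}, \]
where $T^mST^{-m}$ is the action $n\mapsto T^mS^nT^{-m}$. The empty system has \emph{depth at most $h$} for every $h\geq0$. A nonempty system has depth at most $h\geq1$ if it contains an action $T$ such that $\mathcal{T}(T,m)$ has depth at most $h-1$ for every $m\in\Gamma$.

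For a complex-valued function $b$ on a set of scales $\Lambda$ and a positive integer $K$ we define
\[ \mathcal{V}_K(b):=\sup\sum_{a=1}^{K}|b(\lambda_a')-b(\lambda_a)|, \]
where the supremum is over all $\lambda_1\leq\lambda_1'\leq\lambda_2\leq\lambda_2'\leq\cdots\leq\lambda_K\leq\lambda'_K$ from $\Lambda$. When $b(\lambda)=A_\lambda(x)$ we write this quantity as $\mathcal{V}_K(x)$. It is trivially at most $2K$, and our task is to save a power of $K$ outside a very small set.

\begin{proposition}\label{prop:depth}
Suppose that a system consists of at most $k$ actions whose transformations generate a nilpotent group of step at most $s$. Then it has depth at most $h(k,s)$, a positive integer depending only on $k$ and $s$. One can take $h(k,1)=k$.
\end{proposition}

\begin{proposition}\label{prop:tail}
There exists a constant $C=C(d)$ with the following property. For every system of depth at most $h$, all functions $|f_S|\leq1$, every $J\geq2$, every set $\Lambda$ of at most $J$ scales, every positive integer $K$, and every $t\geq1$ we have
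\[ \mu\Big(\mathcal{V}_K>C\sqrt{t(t+\log J)}\,K^{1-2^{-h}}\Big)\leq e^{-t}. \]
\end{proposition}

We postpone the proofs of both propositions and first deduce the main results from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $h\geq1$ from Proposition~\ref{prop:depth}. We claim that
\begin{equation}\label{eq:VKmoment}
\|\mathcal{V}_K\|_{\LL^p}\lesssim_d\sqrt{p(p+\log J)}\,K^{1-2^{-h}}
\end{equation}
for both types of sets $\Lambda$.

Suppose that $\Lambda$ has at most $J$ elements. Let $Z-1$ be a standard exponential random variable. By Proposition~\ref{prop:tail}, the function $K^{-1+2^{-h}}\mathcal{V}_K$ is stochastically dominated by $C(Z+\sqrt{Z\log J})$. Since $\|Z\|_{\LL^p}\lesssim p$, we get \eqref{eq:VKmoment}.

Now suppose that $\Lambda\subseteq[\alpha,e^J\alpha]$. If $K\geq J^2$, then \eqref{eq:lipschitz} gives $\mathcal{V}_K\leq2dJ\leq2dK^{1/2}$, which suffices. If $K<J^2$, partition $[\alpha,e^J\alpha]$ into at most $J^3+1$ intervals of logarithmic length at most $J^{-2}$. Select one element of $\Lambda$ from each interval that meets $\Lambda$. Replacing every scale by the selected scale of its interval preserves non-strict inequalities between scales. By \eqref{eq:lipschitz} it changes $\mathcal{V}_K$ by at most $4dKJ^{-2}\leq4d$. So \eqref{eq:VKmoment} follows from the previous case.

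Finally, take any $\lambda_0<\cdots<\lambda_M$ from $\Lambda$ and arrange the numbers $|A_{\lambda_a}(x)-A_{\lambda_{a-1}}(x)|$ in nonincreasing order. Those with ranks in $[2^q,2^{q+1})$ are each at most $2^{-q}\mathcal{V}_{2^q}(x)$. Hence
\[ V^r_\Lambda\leq\sum_{q=0}^{\infty}2^{-q(1-1/r)}\mathcal{V}_{2^q}. \]
We apply Minkowski's inequality and \eqref{eq:VKmoment}. The resulting geometric series converges because $1/r<2^{-h}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluctuations}]
We show that any exponent $\kappa>2^{h-1}$ works. Choose $2^h<r<2\kappa$ and abbreviate $V_N:=V^r_{\{1,\ldots,N\}}$.

First suppose that the functions are bounded. For $N_q:=\lfloor\exp(\exp(2^q))\rfloor$, Theorem~\ref{thm:main} gives $\|V_{N_q}\|_{\LL^1}=O(2^{q/2})$. Thus $\sum_{q\geq1}q^{-2}2^{-q/2}V_{N_q}$ is finite almost everywhere. Since $V_N$ is nondecreasing in $N$, for almost every $x$ we obtain
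\[ V_N(x)=O_x\big((\log\log N)^{1/2}(\log\log\log N)^2\big). \]
It remains to note that $\mathcal{F}_\varepsilon(N,x)\leq(V_N(x)/\varepsilon)^r$.

In the general case let $A_N^H$ be the averages of the functions $f_i\one_{\{|f_i|\leq H\}}$, $H\in\mathbb{N}$. Put
\[ \mathcal{M}_if(x):=\sup_N\Big(\frac1N\sum_{n<N}|f(T_i^nx)|^{p_i}\Big)^{1/p_i}, \]
interpreted as $\sup|f|$ if $p_i=\infty$. Telescoping and H\"{o}lder's inequality give
\[ \sup_N|A_N-A_N^H|\leq\sum_{i=1}^k\mathcal{M}_i\big(f_i\one_{\{|f_i|>H\}}\big)\prod_{l\neq i}\mathcal{M}_lf_l. \]
By \eqref{eq:maximal} the right hand side is finite almost everywhere and tends to $0$ in measure as $H\to\infty$. It is nonincreasing in $H$, so it also tends to $0$ almost everywhere. Therefore, for almost every $x$ and every $\varepsilon$ there is an $H$ such that each $\varepsilon$-fluctuation of $A_N(x)$ is an $\varepsilon/2$-fluctuation of $A_N^H(x)$. The bounded case completes the proof.
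\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
Choose $\max\{p,2^h\}<q<q'<r$. Suppose that $K\geq1$ of the differences have $\LL^p$-norm, and hence also $\LL^q$-norm, greater than $\varepsilon$. Let $\Lambda$ consist of the scales appearing in these differences. Theorem~\ref{thm:main} with $J=2K$ gives
\[ K\varepsilon^q\leq\|V^q_\Lambda\|_{\LL^q}^q\lesssim_{d,h,q}(\log2K)^{q/2}, \]
so $K\lesssim_{d,h,q,q'}\varepsilon^{-q'}$. All the norms are at most $2$, and we conclude by summing over dyadic values of $\varepsilon$.
\end{proof}

\section{The algebraic part: proof of Proposition~\ref{prop:depth}}\label{sec:algebraic}
For commuting actions we have $\mathcal{T}(T,m)=\mathcal{T}\setminus\{T\}$, so the depth is at most $k$. The general case is a simple instance of the induction from \cite{Wal12}.

Let $G$ be the group in question, with lower central series $G_1=G$, $G_{i+1}=[G,G_i]$, so that $G_{s+1}$ is trivial. All actions produced by successive reductions take values in $G$. For two such actions write $S\equiv_iS'$ if $S^n(S'^{\,n})^{-1}\in G_i$ for every $n\in\Gamma$. This is an equivalence relation, and we call its classes \emph{$i$-classes}. There is only one $1$-class, while the $(s+1)$-classes are singletons.

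Let $T$ belong to an $i$-class $\mathcal{C}$ and let $m\in\Gamma$. We make two observations.
\begin{itemize}
\item[(a)] If $S\notin\mathcal{C}$, then $T^mST^{-m}\notin\mathcal{C}$. Indeed, conjugation by $T^m$ fixes $T$ and preserves the relation $\equiv_i$, as $G_i$ is normal.
\item[(b)] If $i\leq s$ and $S\in\mathcal{C}$, then $T^mST^{-m}\equiv_{i+1}S$. Indeed, $T^m=gS^m$ for some $g\in G_i$, so $T^mS^nT^{-m}S^{-n}=gS^ng^{-1}S^{-n}\in G_{i+1}$.
\end{itemize}

By downward induction on $i$ we construct numbers $h_i(k)$ with the following property. Given a system of at most $k$ actions and an $i$-class $\mathcal{C}$, one can make the system disjoint from $\mathcal{C}$ by at most $h_i(k)$ reductions, each performed at a member of $\mathcal{C}$, whichever $m$ is presented at each step.

By (a) we can take $h_{s+1}(k)=1$. Let $i\leq s$. The system meets at most $k$ of the $(i+1)$-classes contained in $\mathcal{C}$. By (a) and (b), if such a subclass is disjoint from the system, then it remains so after any reduction at a member of $\mathcal{C}$. Hence we can empty the subclasses one after another, using the induction hypothesis. Each reduction at most doubles the number of actions. So we can take $h_i(k)=a_k$, where
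\[ a_0:=0,\qquad a_{q+1}:=a_q+h_{i+1}(2^{a_q}k). \]
For $i=1$ the process ends with the empty system, so the depth is at most $h_1(k)$. \qed

\section{The analytic part: proof of Proposition~\ref{prop:tail}}\label{sec:analytic}
We use induction on $h$, with a single constant $C$ that will be chosen at the end. Implicit constants in this section depend only on $d$. In particular, they do not depend on $h$ or $C$.

For the empty system $\mathcal{V}_K=0$, which settles the case $h=0$. Let $\mathcal{T}$ be a nonempty system of depth at most $h\geq1$. Fix $T\in\mathcal{T}$ such that all reductions $\mathcal{T}(T,m)$ have depth at most $h-1$. Enumerate the scales of $\Lambda$ as $\lambda_1<\lambda_2<\cdots$ and abbreviate $A_j:=A_{\lambda_j}$, $\nu_j:=\nu_{\lambda_j}$. The indices $i,j$ always range over this enumeration. Put
\[ V:=C\sqrt{t(t+\log J)}\,K^{1-2^{-h}},\qquad E:=\{\mathcal{V}_K>V\},\qquad\delta:=\mu(E), \]
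and suppose, for contradiction, that $\delta>e^{-t}$.

\subsection{Levels of density}
For $x\in E$ we choose, measurably, indices $j_1\leq j_1'\leq\cdots\leq j_K\leq j_K'$ and complex numbers $\omega_a$ of modulus $1$, all depending on $x$, such that
\[ \omega_a\big(A_{j_a'}(x)-A_{j_a}(x)\big)\geq0\ \text{ for each }a,\qquad\sum_{a=1}^K\omega_a\big(A_{j_a'}(x)-A_{j_a}(x)\big)>V. \]

The density of $E$ along the orbit of $T$ is measured by
\[ \rho_j(x):=\max_{i\geq j}M^T_{\lambda_i}\one_E(x). \]
Let the \emph{level} $\ell_j(x)$ be the least integer $\ell\geq0$ such that $\rho_j(x)\leq2^\ell\delta$. It is nonincreasing in $j$ and it is at most
\[ \ell_*:=\lceil\log_2(1/\delta)\rceil\leq3t. \]
Consequently, for each $x\in E$ there are at most $\ell_*$ values of $a$ with $\ell_{j_a}(x)\neq\ell_{j_a'}(x)$. The corresponding increments add up to at most $2\ell_*$.

We sort the other increments by their level. For $0\leq\ell\leq\ell_*$ and $x\in E$ define
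\[ c_j^\ell(x):=\sum_{a\,:\,\ell_{j_a}(x)=\ell_{j_a'}(x)=\ell}\omega_a\big(\one_{\{j=j_a'\}}-\one_{\{j=j_a\}}\big), \]
and let $c_j^\ell(x):=0$ for $x\notin E$. Then
\begin{equation}\label{eq:linearized}
(V-2\ell_*)\delta\leq\sum_{\ell=0}^{\ell_*}\sum_j\int_Xc_j^\ell A_j\dd\mu
\end{equation}
and
\begin{equation}\label{eq:count}
\sum_{\ell=0}^{\ell_*}\sum_j\|c_j^\ell\|_{\LL^1}\leq2K\delta.
\end{equation}
For any index $q$ at most one $a$ satisfies $j_a\leq q<j_a'$. This gives
\begin{equation}\label{eq:partial}
\Big|\sum_{i\leq q}c_i^\ell\Big|\leq\one_E,
\end{equation}
so in particular $|c_j^\ell|\leq2$. For the same reason, every sequence $b=(b_i)$ with $|b_i|\leq1$ satisfies
\begin{equation}\label{eq:partialvar}
\Big|\sum_{i\leq q}c_i^\ell(x)b_i\Big|\leq\one_E(x)\big(\mathcal{V}_K(b)+1\big).
\end{equation}
Finally, $c_j^\ell(x)\neq0$ implies $\ell_j(x)=\ell$. Since $Q_{\lambda_j}-Q_{\lambda_j}\subseteq B_{\lambda_j}$, it follows that
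\begin{equation}\label{eq:density}
\int_\Gamma\one_E(T^{m-n}x)\dd\nu_j(m)\leq2^d2^\ell\delta\quad\text{whenever }c_j^\ell(x)\neq0\text{ and }n\in Q_{\lambda_j}.
\end{equation}

\subsection{Dual functions}
Write
\[ F_m(x):=\prod_{S\in\mathcal{T}\setminus\{T\}}f_S(S^mx) \]
and define
\[ u_j^\ell(z):=\int_\Gamma(c_j^\ell F_m)(T^{-m}z)\dd\nu_j(m),\qquad U^\ell:=\sum_ju_j^\ell. \]
Since $T$ preserves the measure, $\int c_j^\ell A_j\dd\mu=\int f_Tu_j^\ell\dd\mu$. Thus the right hand side of \eqref{eq:linearized} is at most $\sum_\ell\|U^\ell\|_{\LL^1}$.

We claim that
\begin{equation}\label{eq:support}
\mu(U^\ell\neq0)\lesssim2^{-\ell}.
\end{equation}
This is trivial for $\ell=0$. If $\ell\geq1$ and $U^\ell(z)\neq0$, then $c_j^\ell(T^{-m}z)\neq0$ for some $j$ and some $m\in Q_{\lambda_j}$. By minimality of the level, there is an $i\geq j$ such that
\[ M^T_{\lambda_i}\one_E(T^{-m}z)>2^{\ell-1}\delta. \]
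As $B_{\lambda_i}-m\subseteq B_{2\lambda_i}$, we get $M^T_{2\lambda_i}\one_E(z)>2^{\ell-1-d}\delta$. Now \eqref{eq:support} follows from \eqref{eq:maximal}.

Applying the Cauchy--Schwarz inequality, first on $X$ and then in $\ell$, we arrive at
\begin{equation}\label{eq:toL2}
(V-2\ell_*)\delta\lesssim\sum_{\ell=0}^{\ell_*}2^{-\ell/2}\|U^\ell\|_{\LL^2}\lesssim\Big(t\sum_{\ell=0}^{\ell_*}2^{-\ell}\|U^\ell\|_{\LL^2}^2\Big)^{1/2}.
\end{equation}

In the next two subsections we fix $\ell$ and omit it from $c_j$, $u_j$, and $U$. We also set
\[ \theta:=2^\ell\delta,\qquad L:=2(t+\log J). \]
Expanding the square gives
\begin{equation}\label{eq:expand}
\|U\|_{\LL^2}^2\leq2\sum_j\Big|\Big\langle u_j,\sum_{i\leq j}u_i\Big\rangle\Big|.
\end{equation}
Fix $j$ and let $q$ be the number of scales in $\Lambda$ that do not exceed $e^{-L}\lambda_j$. We split the inner sum into the neighboring scales, $q<i\leq j$, and the distant scales, $i\leq q$.

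\subsection{Neighboring scales}
Put $P_i:=\sum_{l\leq i}c_l$ and $P_0:=0$. Summation by parts gives, for each $y\in X$,
\[ \sum_{i=q+1}^jc_i(y)\nu_i=P_j(y)\nu_j-P_q(y)\nu_{q+1}-\sum_{i=q+1}^{j-1}P_i(y)(\nu_{i+1}-\nu_i). \]
By \eqref{eq:partial}, the density of this measure is dominated in absolute value by that of $\one_E(y)\sigma$, where
\[ \sigma:=\nu_j+\nu_{q+1}+\sum_{i=q+1}^{j-1}|\nu_{i+1}-\nu_i|. \]
The measure $\sigma$ does not depend on $y$ and is carried by $Q_{\lambda_j}$. Since $\lambda_{q+1}>e^{-L}\lambda_j$, estimate \eqref{eq:lipschitz} shows that its mass is at most $2+2dL$. It follows that
\[ \Big|\sum_{i=q+1}^ju_i(z)\Big|\leq\int_\Gamma\one_E(T^{-n}z)\dd\sigma(n). \]
Inserting the definition of $u_j$, substituting $z=T^mx$, and using \eqref{eq:density}, we obtain
\begin{align}
\Big|\Big\langle u_j,\sum_{i=q+1}^ju_i\Big\rangle\Big|
&\leq\int_X|c_j(x)|\int_\Gamma\int_\Gamma\one_E(T^{m-n}x)\dd\nu_j(m)\dd\sigma(n)\dd\mu(x)\nonumber\\
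&\lesssim L\theta\|c_j\|_{\LL^1}.\label{eq:near}
\end{align}

\subsection{Distant scales}
Let $i\leq q$. By the definition of $u_i$,
\[ \langle u_j,u_i\rangle=\int_X\int_\Gamma u_j(T^ny)\,\overline{c_i(y)F_n(y)}\dd\nu_i(n)\dd\mu(y). \]
For $n\in Q_{\lambda_i}$ we replace $m$ by $m+n$ in the integral defining $u_j(T^ny)$. By \eqref{eq:folner} this yields
\[ \Big|u_j(T^ny)-\int_\Gamma c_j(T^{-m}y)F_{m+n}(T^{-m}y)\dd\nu_j(m)\Big|\lesssim e^{-L}. \]
The crucial point is that the factor $c_j(T^{-m}y)$ no longer depends on $n$. Therefore
\begin{equation}\label{eq:reduced}
\Big|\langle u_j,u_i\rangle-\int_\Gamma\int_Xc_j(T^{-m}y)\,\overline{c_i(y)}\,A_i^{(m)}(y)\dd\mu(y)\dd\nu_j(m)\Big|\lesssim e^{-L},
\end{equation}
where
\[ A_i^{(m)}(y):=\int_\Gamma F_{m+n}(T^{-m}y)\,\overline{F_n(y)}\dd\nu_i(n). \]
The last integrand equals
\[ \prod_{S\in\mathcal{T}\setminus\{T\}}(f_S\circ S^m\circ T^{-m})(T^mS^nT^{-m}y)\,\overline{f_S(S^ny)}. \]
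So $A_i^{(m)}$ are averages of the system $\mathcal{T}(T,m)$, formed from functions that are bounded by $1$ and do not depend on $i$.

Let $\mathcal{V}_K^{(m)}$ be the corresponding quantity over $\Lambda$. We apply the induction hypothesis with $L$ in place of $t$. For each $m$ it shows that
\[ \mathcal{V}^{(m)}_K\leq W:=2CLK^{1-2^{1-h}} \]
outside a set of measure at most $e^{-L}$. On that set we still have the trivial bound $\mathcal{V}_K^{(m)}\leq2J$.

Now sum \eqref{eq:reduced} over $i\leq q$ and use \eqref{eq:partialvar}. This gives
\begin{align}
\Big|\Big\langle u_j,\sum_{i\leq q}u_i\Big\rangle\Big|
&\lesssim\int_\Gamma\int_X|c_j(T^{-m}y)|\,\one_E(y)\big(\mathcal{V}_K^{(m)}(y)+1\big)\dd\mu(y)\dd\nu_j(m)+Je^{-L}\nonumber\\
&\lesssim(W+1)\int_X|c_j(x)|\int_\Gamma\one_E(T^mx)\dd\nu_j(m)\dd\mu(x)+Je^{-L}\nonumber\\
&\lesssim(W+1)\theta\|c_j\|_{\LL^1}+Je^{-L}.\label{eq:far}
\end{align}
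The last step is \eqref{eq:density} with $n=0$.

\subsection{Closing the induction}
Our choice of $L$ ensures that $J^2e^{-L}=e^{-2t}<\delta^2$. Hence \eqref{eq:expand}, \eqref{eq:near}, and \eqref{eq:far} combine into
\[ \|U^\ell\|_{\LL^2}^2\lesssim(W+L)\,2^\ell\delta\sum_j\|c_j^\ell\|_{\LL^1}+\delta^2. \]
Multiplying by $2^{-\ell}$, summing in $\ell$, and using \eqref{eq:count}, we get
\[ \sum_{\ell=0}^{\ell_*}2^{-\ell}\|U^\ell\|_{\LL^2}^2\lesssim(W+L)K\delta^2. \]
We substitute this into \eqref{eq:toL2}. The factor $\delta$ cancels, and we are left with
\[ V\lesssim t+\sqrt{tK(W+L)}\lesssim\sqrt{C+1}\,\sqrt{t(t+\log J)}\,K^{1-2^{-h}}. \]
By the definition of $V$, this says that $C\leq C_0\sqrt{C+1}$ for a constant $C_0$ depending only on $d$. That is false once $C$ is chosen large enough in terms of $d$. The contradiction completes the induction and the proof of Proposition~\ref{prop:tail}. \qed

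\section{Proof of Theorem~\ref{thm:pinned}}\label{sec:pinned}
We use the following consequence of Szemer\'{e}di's theorem \cite[Lemma~8]{DK22}. There exists $\vartheta=\vartheta(n,d,\gamma)>0$ such that every measurable set $A'\subseteq[0,1]^d$ of measure at least $\gamma/2$ satisfies
\begin{equation}\label{eq:szemeredi}
\int_{A'}\mathcal{P}_\lambda(A';x)\dd x\geq\vartheta\quad\text{for all }0<\lambda\leq1.
\end{equation}

We may assume that $A$ is a Borel set. Regard it as a subset of the torus $X=(\mathbb{R}/n\mathbb{Z})^d$, equipped with the commuting actions $T_i^yx:=x+iy$, $i=1,\ldots,n-1$, of $\mathbb{R}^d$. For $x\in[0,1]^d$ and $\lambda\leq1$ no progression wraps around the torus. So $\mathcal{P}_\lambda(A;x)$ equals $A_\lambda(x)$ with all functions equal to $\one_A$, and we can take $h=n-1$.

Split $\Lambda=[2^{-J},1]$ into $K$ consecutive closed intervals $I_1,\ldots,I_K$ of equal logarithmic length, and let
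\[ O_a(x):=\sup_{\lambda,\lambda'\in I_a}|\mathcal{P}_\lambda(A;x)-\mathcal{P}_{\lambda'}(A;x)|. \]
Then $\sum_aO_a\leq\mathcal{V}_K$ on $[0,1]^d$. By \eqref{eq:VKmoment} with $p=1$, some index $a$ satisfies
\[ \int_{[0,1]^d}O_a(x)\dd x\lesssim_{n,d}\sqrt{\log J}\,K^{-2^{1-n}}. \]
We can choose $K\lesssim_{n,d,\gamma}(\log J)^{2^{n-2}}$ so large that this integral is at most $\gamma\vartheta/4$. Then $O_a\leq\vartheta/2$ outside a set of measure at most $\gamma/2$. The interval $[\alpha,\beta]:=I_a$ has the required length, as $\log_2(\beta/\alpha)=J/K$.

Next, consider $A':=\{x\in A:\mathcal{P}_\beta(A;x)<\vartheta\}$. Its measure is smaller than $\gamma/2$. Otherwise \eqref{eq:szemeredi} would give
\[ \vartheta\leq\int_{A'}\mathcal{P}_\beta(A';x)\dd x\leq\int_{A'}\mathcal{P}_\beta(A;x)\dd x<\vartheta. \]
Every $x\in A\setminus A'$ with $O_a(x)\leq\vartheta/2$ satisfies $\mathcal{P}_\lambda(A;x)\geq\vartheta/2$ for all $\lambda\in[\alpha,\beta]$. This proves Theorem~\ref{thm:pinned}. \qed

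\begin{remark}
The same pigeonholing shows that the averages \eqref{eq:averages} of bounded functions converge almost everywhere along suitable long windows. By Corollary~\ref{cor:norm} they converge in $\LL^1$. Split $[e^J,e^{2J}]$ into $\lceil(\log J)^{2^h}\rceil$ intervals of equal logarithmic length. By \eqref{eq:VKmoment}, the oscillation over one of them has $\LL^1$-norm $O((\log J)^{-1/2})$. Let $J$ run through a rapidly increasing sequence and apply the Borel--Cantelli lemma. We obtain $c>0$ and integers $N_1<N_2<\cdots$, depending on the system and the functions, such that $A_N$ converges almost everywhere as $N\to\infty$ through
\[ \bigcup_{i}\big[N_i,\ N_i^{1+c(\log\log N_i)^{-2^h}}\big]. \]
\end{remark}

\end{document}
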